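\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Question}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Cond}[Thm]{Condition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rat}{\dashrightarrow}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\ur}{ur}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}
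\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Rational maps from very general hypersurfaces]{Generically finite rational maps from very general hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine asymptotically the smallest degree of a non-birational, generically finite rational map from a very general complex hypersurface of degree $d$ to an arbitrary variety.
This degree is $d-O(d^{0.525})$, where the implied constant is absolute.
The estimate is independent of the dimension and applies to Fano hypersurfaces of every index, including unirational ones.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the subfields of finite index in the function field of a very general hypersurface.
We study them by combining degenerations in characteristic $0$ with reduction to inseparable covers in characteristic $p$, a technique that goes back to Koll\'ar \cite{Ko95}.
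We begin with the relevant invariants and what is known about them.

For a complex variety $X$ of dimension $n\ge1$, let $\mu(X)$ be the least integer $\delta\ge2$ for which there is a dominant rational map $X\rat Y$ of degree $\delta$ to some variety $Y$.
Equivalently, $\mu(X)$ is the least index of a proper subfield of $\C(X)$ containing $\C$.
The \emph{degree of irrationality} $\irr(X)$ is the least degree of a dominant rational map $X\rat\PP^n$.
If $X$ is an irrational hypersurface of degree $d$, then projection from a point of $X$ shows that
\[
\mu(X)\le\irr(X)\le d-1.
\]
A lower bound for $\mu(X)$ must exclude targets about which nothing is known in advance.
Even the inequality $\mu(X)\ge3$ says that $X$ has no birational involution.

Let $X\subset\PP^{n+1}$ be a very general hypersurface of degree $d$, with $n\ge 2$.
If $d\ge2n+1$, then $\irr(X)=d-1$ by Bastianelli, De Poi, Ein, Lazarsfeld and Ullery \cite{BDELU}.
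If $d\ge2n+2$, the work of Lazarsfeld and Martin \cite{LM} on self-correspondences gives $\mu(X)=d-1$.
The possible targets for hypersurfaces of general type are studied in \cite{LP,LLZ}.
These results rest on the positivity of the canonical bundle.

Much less is known for Fano hypersurfaces.
Chen and Stapleton \cite{CS} proved that $\irr(X)\ge\frac14\sqrt{n+2}$ when $d\ge n+1-\frac14\sqrt{n+2}$.
Fiammengo \cite{Fi} recently refined their argument: a generically finite map from $X$ to a ruled variety has degree at least $\min\{p,(p+1)\lfloor d/p\rfloor-n\}$ for $n\ge 3$ and every prime $p\le d$.
For arbitrary targets, Chen, Ji and Stapleton \cite{CJS} showed that $\Bir(X)$ is torsion-free, so that $\mu(X)\ge3$, when $d\ge5\lceil(n+3)/6\rceil$.
All of these bounds require $d>2n/3$.
Without any restriction on $n$, Hotchkiss \cite{Ho} for $d\ge5$, and B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} for $d=4$, proved that $X$ is not stably rational.
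This gives $\irr(X)\ge2$ but no information on $\mu(X)$.

Our main theorem says that projection from a point is asymptotically optimal among all non-birational maps, uniformly in the dimension.

\begin{Thm}\label{thm:main1}
There is an absolute constant $c_0$ such that a very general complex hypersurface $X$ of degree $d\ge3$ and dimension $n\ge4$ satisfies
\[
d-c_0\,d^{0.525}\le\mu(X)\le d-1.
\]
\end{Thm}

Dimensions $2$ and $3$ are covered by \cite{LM}.
The exponent comes from gaps between primes, as the following explicit version shows.
Let $A(d)$ be the least integer $A\ge8$ such that $(A-1)(A-2)\ge2d$ and every interval $[x,x+A]$ with $0\le x\le d$ contains a prime.

\begin{Thm}\label{thm:main2}
Let $X$ be a very general complex hypersurface of degree $d$ and dimension $n\ge4$.
Then every dominant generically finite rational map $X\rat Y$ of degree less than $d-7A(d)$ is birational.
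\end{Thm}

Baker, Harman and Pintz \cite{BHP} proved that $[x-x^{0.525},x]$ contains a prime for all large $x$.
Hence $A(d)=O(d^{0.525})$, and Theorem \ref{thm:main1} follows from Theorem \ref{thm:main2}.
The bound has content only for large $d$, and we do not obtain the exact value of $\mu(X)$.

\begin{Question}
Is $\mu(X)=d-1$ for a very general hypersurface of degree $d\ge4$ and any dimension $n\ge2$?
\end{Question}

Here is an outline of the proof.
We degenerate $X$ to the union of a cone $Y_1$ over a plane curve of degree $a$ and a hypersurface $Y_2$ of degree $d-a$.
If the double locus $D=Y_1\cap Y_2$ is rigid enough, a non-birational map of small degree must send $Y_1$ and $Y_2$ onto the same component of the limit of the target.
The degrees on $Y_1$ and $Y_2$ then add up, and the first is at least $a-1$.
This gives an induction on $d$.
The required rigidity includes a lower bound for $\mu(D)$, which we get by running the same induction once more, inside the cone.
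The remaining input comes from characteristic $p$.
When $d-a=p+1$, the generic fiber of $D$ over the curve acquires, after a field extension, a reduction which is the union of a hyperplane and a geometrically non-reduced hypersurface of degree $p$.

Section \ref{sec:prelim} fixes notation and collects standard facts.
In Section \ref{sec:charp} we study hypersurfaces with such a reduction, and in Section \ref{sec:curves} we construct the reduction for hypersurfaces fibered over curves.
Section \ref{sec:graph} describes how finite maps behave along a non-ruled double locus.
Theorem \ref{thm:main2} is proved in Section \ref{sec:proof}, and Section \ref{sec:cor} lists some consequences.

\section{Preliminaries}\label{sec:prelim}

\subsection{Ruled fields and valuations}

A finitely generated extension $L/F$ is \emph{ruled} if $L=L_0(s)$ with $F\subset L_0$ and $s$ transcendental over $L_0$.
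For a complex variety $X$, let $\ur(X)$ be the least degree of a finite extension of $\C(X)$ which is ruled over $\C$, and put $\ur(X)=\infty$ if there is none.
We write $\kappa(\cdot)$ for the residue field of a valuation or a point.

\begin{Lem}[\cite{Ohm,Ab}; see also {\cite[VI.1]{Ko96}}]\label{lem:ruled}
Let $R$ be a discrete valuation ring with fraction field $F$ of characteristic $0$ and residue field $\lambda$.
Let $L/F$ be finitely generated, and let $v$ be an extension to $L$ of the valuation of $R$ with $\trdeg_\lambda\kappa(v)=\trdeg_FL$.
Then $\kappa(v)$ is ruled over $\lambda$ in each of the following cases.
\begin{enumerate}
\item $L$ is ruled over $F$.
\item $v$ is centered at a regular point of codimension at least $2$ on a model of $L$ of finite type over $R$.
\end{enumerate}
\end{Lem}

If a field extension in characteristic $0$ has degree less than a prime $p$, then its Galois closure has degree prime to $p$.
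For any valuation of residue characteristic $p$, the ramification indices and residue degrees in that closure are then prime to $p$.
In particular the residue extensions are separable.

\begin{Lem}\label{lem:tame}
Let $M'\subset M\subset\Omega$ be fields with $\Omega/M'$ Galois of degree prime to $p$, and let $v$ be a valuation of $\Omega$ of residue characteristic $p$.
If $\sigma\in\Gal(\Omega/M')$ satisfies $v(\sigma x-x)>v(x)$ for all $x\in M^*$, then $\sigma|_M$ is the identity.
\end{Lem}

\begin{proof}
We use the ramification theory of \cite[Chapter 5]{EP}.
We may replace $\sigma$ by $\sigma\tau$ for any $\tau\in\Gal(\Omega/M)$.
Since $v\circ\sigma$ and $v$ agree on $M$, we can arrange that $\sigma$ preserves $v$.
It acts trivially on the residue field of $M$, so we can arrange that it lies in the inertia group.
The character $x\mapsto\overline{\sigma x/x}$ of the value group is trivial on $v(M^*)$, so we can arrange that $\sigma$ lies in the ramification group.
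This is a $p$-group, hence trivial.
\end{proof}

\subsection{Hypersurface sections of cones}

Let $V\subset\PP^r$ be a complex variety of positive dimension with a resolution $\tilde V$, and let $k\ge2$.
We take $\tilde V=V$ if $V$ is smooth.
The $\PP^k$-bundle
\[
\pi\colon P_V=\PP_{\tilde V}(\cO(1)\oplus\cO^{\oplus k})\to\tilde V
\]
has a birational morphism onto the cone over $V$ in $\PP^{r+k}$.
A form is called \emph{generic} if its coefficients are algebraically independent over a finitely generated field of definition of all previously chosen data.

\begin{Def}
We denote by $X(V,e,k)\subset P_V$ the zero locus of a generic form of degree $e$ on $\PP^{r+k}$.
\end{Def}

This is a smooth irreducible variety.
Two choices of the form differ by an automorphism of $\C$, so $\mu$ and $\ur$ do not depend on the choice.
The general fiber of $\pi\colon X(V,e,k)\to\tilde V$ is a smooth hypersurface with affine equation
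\begin{equation}\label{eq:fiber}
\sum_{|\alpha|\le e}f_\alpha\,y_1^{\alpha_1}\cdots y_k^{\alpha_k}=0,
\end{equation}
where $f_\alpha$ is a generic polynomial of degree at most $e-|\alpha|$ in the affine coordinates of $\PP^r$.
By Kawamata--Viehweg vanishing, $h^{1,0}(X(V,e,k))=h^{1,0}(\tilde V)$.
Thus every holomorphic $1$-form on $X(V,e,k)$ comes from $\tilde V$.

A very general hypersurface of degree $d$ and dimension $n$ is birational to $X(\PP^2,d,n-1)$.
If $\Sigma\subset\PP^3$ is the cone over a smooth plane curve $C$ and $k\ge3$, then
\begin{equation}\label{eq:shift}
X(C,e,k)\ \text{ is birational to }\ X(\Sigma,e,k-1).
\end{equation}

\subsection{Retractions}

The next notion describes the correspondences that we shall have to exclude.

\begin{Def}\label{def:retr}
Let $Y$ and $D$ be smooth projective varieties over a field of characteristic $0$, with $\dim Y=\dim D+1$.
A \emph{$\delta$-retraction} from $Y$ to $D$ is a rational map $\rho\colon Y\rat\Sym^mD$, with $m\le\delta$, for which there exist
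\begin{itemize}
\item a prime divisor $D'$ on a smooth projective birational model of $Y$,
\item a dominant rational map $\varphi\colon D'\rat D$ of degree at most $\delta$, and
\item $\theta\in\Bir(D)$ and integers $m_1>0$, $m_2\ge0$ with $m_1+m_2=m$,
\end{itemize}
such that $\rho(x)=m_1\varphi(x)+m_2\,\theta(\varphi(x))$ for general $x\in D'$.
It is \emph{pure} if $m_2=0$.
\end{Def}

\subsection{Results on curves and hypersurfaces}

A smooth plane curve of degree $a\ge 2$ has gonality $a-1$.
A smooth complete intersection curve of type $(a_1,a_2)$ in $\PP^3$, with $2\le a_1\le a_2$, has gonality at least $(a_1-1)a_2$ \cite[Exercise 4.12]{La}.
Every curve of genus $g$ has gonality at most $(g+3)/2$.

\begin{Lem}\label{lem:rank}
Let $\theta$ be an automorphism of a smooth projective curve $Z$ of genus $g\ge2$, and let $m_1>0$ and $m_2\ge0$.
Then the endomorphism $m_1+m_2\theta^*$ of $H^0(Z,K_Z)$ has rank at least $\gon(Z)-3$.
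\end{Lem}

\begin{proof}
The kernel lies in the $(-1)$-eigenspace of $\theta^*$, because $\theta$ has finite order.
If $\theta^2\ne1$, this eigenspace has dimension at most $g(Z/\theta^2)\le(g+1)/2$, so the rank is at least $(g-1)/2$.
If $\theta^2=1$, the rank is at least $g(Z/\theta)$, and $\gon(Z)\le2\gon(Z/\theta)\le g(Z/\theta)+3$.
\end{proof}

\begin{Lem}\label{lem:variation}
Let $e\ge6$ and $k\ge2$.
Consider the vector space of pairs of forms of degree $e$ on $\PP^k$ that agree on a given coordinate hyperplane.
If a pair is generic over $\Q$ in this space, then the two hypersurfaces are not birational.
\end{Lem}

\begin{proof}
Suppose that they are.
Applying automorphisms of $\C$ and permuting coordinates, the same holds for all such generic pairs.
Choose independent generic forms $F$ of degree $e$ and $G_0,\dots,G_k$ of degree $e-1$.
Consecutive members of the sequence $F,\ F+y_0G_0,\ \dots,\ F+\sum_{i=0}^k y_iG_i$ form such pairs, and the first and last members are independent.
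So two very general hypersurfaces of degree $e$ in $\PP^k$ are birational.

If $e\ge k+1$, the canonical class is ample, or it is trivial and the Picard number is one.
The two hypersurfaces are then isomorphic, which is absurd.
If $e\le k$, we use two results.
A very general hypersurface of degree at least $5$ and positive dimension is not stably rational \cite[Theorem 1.1]{Ho}.
If some smooth Fano hypersurface of given degree and dimension is not stably rational, then two very general ones are not stably birational \cite{Sh}.
These give a contradiction.
\end{proof}

\section{Quasilinear reduction in positive characteristic}\label{sec:charp}

\subsection{The special fiber}

Let $\lambda$ be a field of characteristic $p$ and $k\ge2$.
Let $a_1,\dots,a_k\in\lambda$ be $p$-independent, which means that $da_1,\dots,da_k$ are linearly independent in the module $\Omega^1_\lambda$ of absolute differentials.
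Put
\[
q(u)=a_1u_1^p+\dots+a_ku_k^p,\qquad Q=(q(u)=u_0^p)\subset\PP^k_\lambda,\qquad H=(u_0=0).
\]
The hypersurface $Q$ is integral, and it is an inseparable cover of $\PP^{k-1}$.
Let $\eta$ be its generic point and $\Lambda=\lambda(Q)$.
Statements like the following are familiar in the theory of quasilinear forms; see \cite{To,Sc}.

\begin{Lem}\label{lem:Q}
\begin{enumerate}
\item $Q$ has no point over a separable extension of $\lambda$.
\item If $\Lambda'/\Lambda$ is separable, then $q$ has no nontrivial zero over $\Lambda'$, and $\eta$ is the only $\Lambda'$-point of $Q$.
\item No finite separable extension of $\Lambda$ is ruled over $\lambda$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Differentiating $q(w)=w_0^p$ gives $\sum w_i^p\,da_i=0$.
The $da_i$ remain independent in a separable extension, so $w=0$.

(2) Write $\eta=(1:\bar u_1:\dots:\bar u_k)$.
By the conormal sequence, the only linear relation among the $da_i$ in $\Omega^1_\Lambda$ is $\sum\bar u_i^p\,da_i=0$, up to a scalar.
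The same then holds in $\Omega^1_{\Lambda'}$.
If $q(w)=0$, it follows that $w_i^p=c\,\bar u_i^p$ for some $c$ and all $i$.
Then $0=q(w)=c\,q(\bar u)=c$, so $w=0$.
Hence a $\Lambda'$-point of $Q$ has the form $(1:w)$, and $q(w-\bar u)=0$ gives $w=\bar u$.

(3) Let $\Lambda_0(s)$ be such an extension.
By (2), every $\Lambda_0$-automorphism of $\Lambda_0(s)$ fixes $\bar u$.
As $\Lambda_0$ is infinite, we get $\Lambda\subset\Lambda_0$, which contradicts finiteness.
\end{proof}

\subsection{Lifts to characteristic zero}

We consider the following condition on a smooth hypersurface $W\subset\PP^k_F$ of degree $p+1$.

\begin{Cond}\label{cd:red}
$F$ has characteristic $0$ and is the fraction field of a discrete valuation ring $R$ with residue field $\lambda$ of characteristic $p$.
In suitable coordinates, $W$ has an affine equation $\Phi\in R[u_1,\dots,u_k]$ with reduction $\bar\Phi=q(u)-1$, where $q$ is as above.
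\end{Cond}

The closure $\cW\subset\PP^k_R$ of $W$ then has special fiber $H\cup Q$.

\begin{Prop}\label{prop:local}
Assume Condition \ref{cd:red}, and let $\delta<p$.
\begin{enumerate}
\item No extension of $F(W)$ of degree $\delta$ is ruled over $F$.
\item If $F\subset L'\subset F(W)$ and $[F(W):L']=\delta$, then $\delta=1$.
\item There is no pure $\delta$-retraction from $\PP^k_F$ to $W$.
\item If $F\subset M'\subset F(\PP^k)$, $[F(\PP^k):M']=\delta$, and $\ord_W$ has ramification index $\delta$ over $M'$, then $\delta=1$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $\varpi$ be a uniformizer of $R$.
The ring $\cO_{\cW,\eta}$ defines a discrete valuation $v$ of $L=F(W)$ with uniformizer $\varpi$ and residue field $\Lambda$.

(1) Extend $v$ to the given extension.
Its residue field has degree less than $p$ over $\Lambda$.
Now apply Lemmas \ref{lem:ruled}(1) and \ref{lem:Q}(3).

(2) Let $\Omega$ be the Galois closure of $L/L'$, and let $\tilde v$ extend $v$ to $\Omega$.
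Then $\kappa(\tilde v)$ is separable over $\Lambda$.
Each $L'$-embedding $\sigma\colon L\to\Omega$ is a point of $W(\Omega)$.
By Lemma \ref{lem:Q}(2), it reduces either to the point $\eta$ or to a point of $H\setminus Q$.
In the first case $\tilde v\circ\sigma=v$, and $\sigma$ fixes $\varpi$ and induces the identity on $\Lambda$.
By Lemma \ref{lem:tame}, $\sigma$ is then the inclusion.

So only one embedding induces $v$, and $v$ has local degree one over $L'$.
In particular $\kappa(v|_{L'})=\Lambda$.
If $\delta>1$, there is another embedding $\sigma$, and $v'=\tilde v\circ\sigma$ is centered on $H\setminus Q$, where $\cW$ is smooth over $R$.
As $v'$ extends $v|_{L'}$, the field $\kappa(v')$ has degree less than $p$ over $\Lambda$.
On the other hand it is ruled over $\lambda$: either it equals $\lambda(H)$, or Lemma \ref{lem:ruled}(2) applies.
This contradicts Lemma \ref{lem:Q}(3).

(3) Let $\rho,m,D',\varphi$ be as in Definition \ref{def:retr}.
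Put $F'=F(D')$, and let $P\in W(F')$ be the point given by $\varphi$.
The generic value of $\rho$ is a class in $\CH_0(W_{F(\PP^k)})=\CH_0(W)$, so it is represented by a cycle $z$ defined over $F$.
Specializing along $D'$ gives $m[P]=[z]$ in $\CH_0(W_{F'})$.

Extend $v$ to $F'$.
The residue field $\Lambda'$ is separable over $\Lambda$, because $[F':L]<p$.
By Lemma \ref{lem:Q}(2), all closed points of $(H\cap Q)_{\Lambda'}$ have degree divisible by $p$.
Therefore the degree of the part of a cycle outside $H$ defines a homomorphism
\[
\CH_0((H\cup Q)_{\Lambda'})\to\Z/p.
\]
Compose it with the specialization map from $\CH_0(W_{F'})$ \cite[20.3]{Fu}.
The point $P$ specializes to $\eta$ and is sent to $1$.
The specialization of $z$ is defined over $\lambda$, so $z$ is sent to $0$ by Lemma \ref{lem:Q}(1).
Thus $p$ divides $m$, a contradiction.

(4) Put $M=F(u_1,\dots,u_k)$.
Let $\Omega$ be the Galois closure of $M/M'$, and fix $\sigma\in\Gal(\Omega/M')$.
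We show that $\sigma|_M$ is the identity.

The local ring $\cO$ of $\PP^k_R$ at $\eta$ is regular of dimension $2$, with parameters $\varpi$ and $\Phi$.
There is a sequence of blow-ups of closed points $T\to\Spec\cO$ such that $\sigma u=(\sigma u_1,\dots,\sigma u_k)$ defines a morphism to $\PP^k_R$ from the normalization $\tilde T$ of $T$ in $\Omega$.
To find it, take a $\Gal(\Omega/M)$-equivariant modification on which $\sigma u$ is a morphism, and dominate its quotient by point blow-ups.

On $T$ there is a chain of prime divisors $N_0,\dots,N_l$ in which $N_0$ and $N_l$ are the strict transforms of $(\Phi=0)$ and $(\varpi=0)$, and $N_i\cong\PP^1_\Lambda$ for $0<i<l$.
By going-up and going-down, it lifts to prime divisors $\tilde N_i\subset\tilde T$ with closed points $x_i\in\tilde N_i\cap\tilde N_{i+1}$.
Let $\Lambda_i$ be the function field of $\tilde N_i$.

By hypothesis, $\ord_W$ is the only extension to $M$ of its restriction to $M'$, and the residue extension is trivial.
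Hence $\sigma u=u$ on $\tilde N_0$.
Suppose that $1\le i\le l$ and $\sigma u=u$ on $\tilde N_{i-1}$.
Then $\sigma u$ sends $x_{i-1}$ to $\eta$.
So it sends the generic point of $\tilde N_i$ either to $\eta$ or to the generic point of $\PP^k_\lambda$.
In the first case $Q(\Lambda_i)\ne\emptyset$.
In the second case, the valuation of $\tilde N_i$ extends the Gauss valuation of $\sigma M$.
Then $\Lambda_i$ is separable over $\lambda$, and $Q(\Lambda_i)=\emptyset$.

If $i<l$, then $\Lambda_i$ is a separable extension of $\Lambda$.
So we are in the first case, and $\sigma u=u$ on $\tilde N_i$ by Lemma \ref{lem:Q}(2).
The induction therefore reaches $i=l$.
As $\Lambda_l$ is separable over $\lambda$, we are now in the second case.

Let $w,w'\in\Lambda_l^k$ be the residues of $u$ and $\sigma u$.
Let $\nu$ be a normalized discrete valuation of $\Lambda_l$ centered at $x_{l-1}$.
It extends $\ord_\eta$ on both $\lambda(w)$ and $\lambda(w')$, and $\Lambda_l$ is Galois of degree prime to $p$ over both fields.
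Thus $\nu(\bar\Phi(w))$ and $\nu(\bar\Phi(w'))$ are prime to $p$, and $\kappa(\nu)$ is separable over $\Lambda$.
Since $q$ has no nontrivial zero over $\kappa(\nu)$, the element
\[
\bar\Phi(w')-\bar\Phi(w)=q(w'-w)
\]
is zero or has valuation divisible by $p$.
The leading terms on the left must cancel, so $\bar\Phi(w')/\bar\Phi(w)$ has residue $1$.

Let $\tilde v$ be the composite of the valuation of $\tilde N_l$ with $\nu$.
Every element of $M^*$ is a product of powers of $\varpi$ and $\Phi$ and a $\tilde v$-unit.
We have seen that $\sigma$ fixes $\varpi$, that $\sigma\Phi/\Phi$ has residue $1$, and that $w$ and $w'$ have the same residue at $\nu$.
Hence $\tilde v(\sigma x-x)>\tilde v(x)$ for all $x\in M^*$, and Lemma \ref{lem:tame} finishes the proof.
\end{proof}

\section{Hypersurfaces fibered over curves}\label{sec:curves}

In this section $Z\subset\PP^r$ is a smooth complex projective curve, $p$ is a prime, $k\ge2$, and $D=X(Z,p+1,k)$.
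We write $W$ for the generic fiber of $\pi\colon D\to Z$.

\subsection{Construction of the reduction}

Condition \ref{cd:red} asks for $k$ independent parameters in the residue field, whereas $Z$ supplies only one.
We obtain the others from successive $p$-adic approximations to a single coordinate of $Z$.
The leading part of the equation used below is a $q$-bic form in the sense of \cite{Ch}.

\begin{Lem}\label{lem:model}
Every finitely generated subfield of $\C$ is contained in a finitely generated field of definition $C_0$ of $D\to Z$ such that $W$ satisfies Condition \ref{cd:red} over some extension $F$ of $C_0(Z)$.
\end{Lem}

\begin{proof}
Put $r_i=(p+1)^{k-i}$ for $1\le i\le k$, and put $b=pr_1$.
Choose $\epsilon\in\C$ with $\epsilon^{b+1}=p$.
After a finite extension, a field of definition $C_1$ of $Z$ contains $\epsilon$, and there is a point $z_0\in Z(C_1)$.
The coefficients of \eqref{eq:fiber} remain algebraically independent over $C_1$.
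Fix a discrete valuation of $C_1$ with residue characteristic $p$.

Take affine coordinates on $\PP^r$ centered at $z_0$, such that the first coordinate $\tau$ is a local parameter of $Z$.
Set $t=\tau/p^N$.
By the implicit function theorem, for large $N$ all the coordinates on $Z$ are power series in $t$ whose coefficients are integral and tend to zero.
Write \eqref{eq:fiber} as $\Phi_0+p\Phi_1$, where
\[
\Phi_0=1+t\,y_1^p+\sum_{i=2}^k\epsilon^{\,b-pr_i}\,y_{i-1}y_i^p.
\]
The coefficients of $\Phi_1$ are algebraically independent over $C_1$.
Take the Gauss valuation in these coefficients, and extend it to a discrete valuation of any finitely generated field $C_0$ containing them, $C_1$ and the given subfield.

Let $F$ be the completion of $C_0(\xi_1,\dots,\xi_k,\zeta)$ for the Gauss valuation, and let $R$ be its valuation ring.
Define an element $t\in F$ by the equation $\Phi_0(\xi)=-\epsilon^b\zeta$.
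It is a unit with residue $-\bar\xi_1^{-p}$, so it is transcendental over $C_0$.
The power series above converge at $t$.
They embed $C_0(Z)$ in $F$ and send the coordinates into $R$.

Now substitute $y_i=\xi_i+\epsilon^{r_i}u_i$.
Modulo $p=\epsilon^{b+1}$ we have
\[
y_i^p\equiv\xi_i^p+\epsilon^{pr_i}u_i^p,\qquad
\epsilon^{\,b-pr_i}y_{i-1}\equiv\epsilon^{\,b-pr_i}\xi_{i-1},
\]
the second congruence because $r_{i-1}>pr_i$.
It follows that
\[
\Phi_0+p\Phi_1\equiv\epsilon^b\Bigl(t\,u_1^p+\sum_{i=2}^k\xi_{i-1}u_i^p-\zeta\Bigr)\pmod{\epsilon^{b+1}}.
\]
Dividing by $\epsilon^b\zeta$, we get an equation with reduction $\sum a_iu_i^p-1$, where $a_1=-\bar\xi_1^{-p}/\bar\zeta$ and $a_i=\bar\xi_{i-1}/\bar\zeta$ for $i\ge2$.
These elements are $p$-independent because $\bar\zeta,\bar\xi_1,\dots,\bar\xi_{k-1}$ are.
\end{proof}

\begin{Cor}\label{cor:fiber}
The four conclusions of Proposition \ref{prop:local} hold for $W\subset\PP^k$ over $\C(Z)$.
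\end{Cor}

\begin{proof}
A counterexample would be defined over $C_0(Z)$ for some $C_0$ as in Lemma \ref{lem:model}.
Extend scalars to $F$.
In (2) and (4) the degrees are unchanged, since $W$ and $\PP^k$ are geometrically integral.
In (1) and (3) we pass to an irreducible component, which does not increase degrees.
\end{proof}

\subsection{The total space}

\begin{Prop}\label{prop:D}
Assume that $g(Z)\ge p$, and let $\delta<p$.
\begin{enumerate}
\item $\ur(D)\ge p$.
\item There is no pure $\delta$-retraction from $P_Z$ to $D$.
\item If $\C\subset M'\subset\C(P_Z)$, $[\C(P_Z):M']=\delta$, and $\ord_D$ has ramification index $\delta$ over $M'$, then $\delta=1$.
\end{enumerate}
\end{Prop}

\begin{proof}
In each case we show that the data are defined over $\C(Z)$, so that Corollary \ref{cor:fiber} applies.
A general point $z\in Z$ is not a Weierstrass point, and hence
\begin{equation}\label{eq:weier}
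h^0(Z,\cO(mz))=1\qquad(1\le m\le\delta).
\end{equation}

(1) If $\C(D)\subset L_0(s)$, then $\C(Z)\subset L_0$ because $Z$ has positive genus.

(2) Let $\rho$ be a pure $\delta$-retraction.
The composite $P_Z\rat\Sym^mD\to\Pic^mZ$ is constant on the fibers of $\pi$, so it has the form $\psi\circ\pi$.
For general $x\in D'$ we have $\psi(\pi(x))=[m\,\pi(\varphi(x))]$.
Thus the image of $\psi$ is the curve of classes $[mz]$, which is birational to $Z$ by \eqref{eq:weier}.
So $\psi(z)=[m\chi(z)]$ for a nonconstant map $\chi\colon Z\to Z$, and $\chi$ is an automorphism since $g(Z)\ge2$.
By \eqref{eq:weier} again, $\rho$ sends the fiber over a general point $z$ into $\Sym^m(D_{\chi(z)})$.
View $P_Z$ as a $\PP^k$-bundle through $\chi\circ\pi$.
Then $\rho$ restricts to a pure $\delta$-retraction from $\PP^k_{\C(Z)}$ to $W$.

(3) The inclusion of $M'$ defines a map $P_Z\rat Y$ of degree $\delta$.
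Let $\rho(x)\in\Sym^\delta Z$ be the image under $\pi$ of the fiber through $x$.
By total ramification, $\rho(x)=\delta\,\pi(x)$ for general $x\in D$.
The class of $\rho(x)$ is constant on the fibers of $\pi$.
So \eqref{eq:weier} gives $\rho(x)=\delta\,\pi(x)$ for general $x\in P_Z$, which means that $\C(Z)\subset M'$.
\end{proof}

\begin{Prop}\label{prop:prim}
If $p\ge5$ and $\gon(Z)\ge p$, then $\mu(D)\ge p$.
\end{Prop}

\begin{proof}
Let $D\rat Y$ have degree $\delta<p$.
The images of its fibers under $\pi$ define a map $\rho\colon Y\rat\Sym^\delta Z$.
Since $\delta<\gon(Z)$, the map $\Sym^\delta Z\to\Pic^\delta Z$ is injective.
All $1$-forms on $D$ come from $Z$, so the composite $D\rat\Sym^\delta Z$ factors through $Z$.
The divisor attached to $z$ contains $z$, so $Z$ has degree at most $\delta$ over the image of $\rho$.

Let $Y\rat Z'$ be the Stein factorization of $\rho$.
As $\C(Z)$ is algebraically closed in $\C(D)$, we obtain a map $Z\to Z'$ of degree at most $\delta$.
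The curve $Z'$ has positive genus, since $\delta<\gon(Z)$.
By Corollary \ref{cor:fiber}, the fields $\C(Y)$ and $\C(Z)$ generate $\C(D)$.
Therefore $D$ is birational over $Z$ to $Y\times_{Z'}Z$, and $\deg(Z\to Z')=\delta$.

Suppose that $\delta>1$.
If $z$ is general and $z'\ne z$ has the same image in $Z'$, then the fibers $D_z$ and $D_{z'}$ are birational.
A curve has only countably many quotients of positive genus.
So $Z\to Z'$ is defined over the algebraic closure of the field of definition $C_1$ of $Z$, and $z'$ is algebraic over $C_1(z)$.
For very general $z$, the coefficients of the polynomials $f_\alpha$ in \eqref{eq:fiber} are therefore algebraically independent over $C_1(z,z')$.
Polynomials of degree one separate $z$ and $z'$.
Hence $(D_z,D_{z'})$ is a generic pair of hypersurfaces of degree $p+1$ with the same section at infinity.
This contradicts Lemma \ref{lem:variation}.
\end{proof}

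\section{Degenerations with a non-ruled double locus}\label{sec:graph}

We now follow a finite map along an edge of a dual graph, as one does for admissible covers of curves \cite{HM}.
Double loci are used as obstructions to stable rationality in \cite{NO}, and degrees of maps are estimated by breaking a variety into components in \cite{CCZ}.

Put $K=\C((t))$.
An \emph{snc model} of a finitely generated extension of $K$ is a regular, flat, projective $\C[[t]]$-scheme with that function field, whose special fiber has simple normal crossing support.
An \emph{admissible blow-up} is the blow-up of a regular connected center that has normal crossings with the special fiber.
By Hironaka's theorems, snc models exist.
Moreover, starting from any snc model, a sequence of admissible blow-ups leads to one that dominates a given projective model.

\subsection{The graph of non-ruled strata}

Let $\Delta(\cX)$ be the graph whose vertices are the components of the special fiber of $\cX$ and whose edges are the irreducible components of their pairwise intersections.
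Let $\Gamma(\cX)$ be the subgraph obtained by deleting the ruled edges.
An edge $\varepsilon$ at a vertex $E$ is a \emph{section} of $E$ if there is a birational map $E\rat\varepsilon\times\PP^1$ identifying the divisor $\varepsilon$ with $\varepsilon\times\{0\}$.

\begin{Cond}\label{cd:chain}
The graph $\Gamma(\cX)$ consists of isolated vertices and one chain, with the following properties.
\begin{enumerate}
\item The end vertices $Y_1$ and $Y_2$ have multiplicity one in the special fiber.
\item All edges are birational to a smooth projective variety $D$.
\item Each interior vertex is birational to $D\times\PP^1$, with its two edges corresponding to $D\times\{0\}$ and $D\times\{\infty\}$.
\end{enumerate}
\end{Cond}

\begin{Lem}\label{lem:tree}
Assume that $\cX$ satisfies Condition \ref{cd:chain}, or that $\Gamma(\cX)$ has no edges.
Let $\cX''\to\cX$ be a sequence of admissible blow-ups, and let $G\subset\Gamma(\cX'')$ be a nonempty subgraph without isolated vertices.
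Then either $G$ has a vertex $E$ of valence one whose edge is a section of $E$, or $G$ is the subdivided chain from $Y_1$ to $Y_2$.
\end{Lem}

\begin{proof}
Consider one blow-up, with center $B$ of codimension $c\ge2$.
If $B$ is not contained in the special fiber, the graph is unchanged.
Otherwise the new vertex is a $\PP^{c-1}$-bundle over $B$.
It meets the components containing $B$ in $\PP^{c-2}$-subbundles, and it meets the other components in ruled varieties.
So the new vertex is isolated in $\Gamma$, unless $c=2$ and $B$ is not ruled.
In that case it subdivides an edge or is attached by a single new edge, and its edges in $\Gamma$ are sections of it.

By induction, each connected component of $\Gamma(\cX'')$ is a tree with a distinguished core, which is one vertex or the subdivided chain.
At every vertex outside the core, the edge pointing to the core is a section.
Take a connected component of $G$.
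If it is not contained in a core, let $E$ be one of its vertices at maximal distance from the core.
If it is a proper part of the chain, let $E$ be an end vertex of it other than $Y_1$ and $Y_2$.
\end{proof}

\subsection{Finite covers}

Let $M/M'$ be a finite extension of finitely generated extensions of $K$.
Let $\cY$ be an snc model of $M'$, and let $\cX'$ be its normalization in $M$.
We call $\cY$ \emph{prepared} if $\cX'\to\cY$ is \'etale outside a simple normal crossing divisor containing the special fiber.
This can always be achieved by admissible blow-ups.

For such $\cY$, define a graph $\Delta(\cX')$ as follows.
Its vertices are the components of the special fiber, and its edges are the points above the generic points of the edges of $\Delta(\cY)$.
By Abhyankar's lemma, $\cX'$ has tame cyclic quotient singularities in codimension $2$, and locally there is exactly one branch above each boundary component of $\cY$.
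This has three consequences.
\begin{enumerate}
\item[(C1)] The edges of $\Delta(\cX')$ are exactly the points of codimension $2$ where two vertices meet.
There is a natural map of graphs $\Delta(\cX')\to\Delta(\cY)$.
\item[(C2)] If a vertex $E$ lies over $E_0$ and $\varepsilon$ is an edge at $E_0$, then the edges at $E$ over $\varepsilon$ correspond bijectively to the extensions of $\ord_\varepsilon$ from $\C(E_0)$ to $\C(E)$.
In particular there is at least one.
\item[(C3)] If an snc model $\cX''$ dominates $\cX'$, then a subdivision of $\Delta(\cX')$ is a subgraph of $\Delta(\cX'')$.
The edges that subdivide an edge $x$ all have function field $\kappa(x)$.
\end{enumerate}
For (C3), note that the minimal resolution at $x$ is a Hirzebruch--Jung chain of projective lines over $\kappa(x)$.
Above $x$, the model $\cX''$ is obtained from it by blowing up closed points.

\begin{Prop}\label{prop:edge}
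Let $\cX$ be an snc model of $M$ satisfying Condition \ref{cd:chain}, and let $\delta<\ur(D)$.
Assume that there is no pure $\delta$-retraction from $Y_1$ to $D$, and no $\delta$-retraction from $Y_2$ to $D$.
\begin{enumerate}
\item No extension of $M$ of degree $\delta$ is ruled over $K$.
\item Let $K\subset M'\subset M$ with $[M:M']=\delta<\mu(D)$, and let $w_i$ be the restriction of $\ord_{Y_i}$ to $M'$.
Then either
\begin{enumerate}
\item[(a)] $w_1=w_2$, or
\item[(b)] $[\C(Y_1):\kappa(w_1)]=\delta$, and $\ord_D$ has ramification index $\delta$ in this extension.
\end{enumerate}
\end{enumerate}
\end{Prop}

\begin{proof}
We begin with (2), and assume that $w_1\ne w_2$.
By flattening \cite{RG}, there is a prepared model $\cY$ of $M'$ whose normalization $\cX'$ in $M$ dominates $\cX$.
Choose admissible blow-ups $\cX''\to\cX$ such that $\cX''$ dominates $\cX'$.

The chain of $\cX$ gives a path from $Y_1$ to $Y_2$ in $\Delta(\cX')$ whose edges have residue field $\C(D)$.
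To see this, localize $\cX$ at the generic point of an edge of the chain.
Over this two-dimensional regular local scheme, the special fiber of $\cX'$ is connected, so (C1) gives a path between the two strict transforms.
The dual graph of $\cX''$ over the same local scheme is a tree.
By (C3), the path is therefore a subdivision of the given edge.

The image of our path in $\Delta(\cY)$ joins $w_1$ to $w_2$.
Its edges are birational to $D$, because $\delta<\mu(D)$.
Choose inside it a path $\gamma$ from $w_1$ to $w_2$ without repeated vertices.
Let $G\subset\Delta(\cX')$ be the full inverse image of $\gamma$.
The edges of $G$ are not ruled, because $\delta<\ur(D)$.
So a subdivision of $G$ is a subgraph of $\Gamma(\cX'')$.
By (C2), $G$ has no isolated vertices, and a vertex of valence one must lie over $w_1$ or $w_2$.

Suppose that $E$ is a vertex of valence one over $w_i$ whose edge $x$ is a section.
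Let $Y_i'$ be the component of $\cY$ given by $w_i$, and let $\varepsilon$ be the edge of $\gamma$ at $Y_i'$.
Put $m=[\C(E):\C(Y_i')]\le\delta$.
The projection of $E$ to its section, followed by the map to $\varepsilon$, gives
\[
Y_i'\rat\Sym^mE\rat\Sym^m\varepsilon .
\]
By (C2), $\ord_x$ is the only extension of $\ord_\varepsilon$ to $\C(E)$.
So this map sends a general point $y\in\varepsilon$ to $my$.
Compose it with $Y_i\rat Y_i'$, and let $D'$ be any prime divisor over $Y_i$ that lies above $\varepsilon$.
We obtain a pure $\delta$-retraction from $Y_i$ to $D$, contrary to assumption.

By Lemma \ref{lem:tree}, $G$ is therefore the chain from $Y_1$ to $Y_2$.
By (C2), its image in $\gamma$ can change direction only at $w_1$ or $w_2$.
Suppose that some interior vertex of $G$ lies over $w_1$ or $w_2$.
Then the first such vertex $E$, counting from $Y_1$, lies over $w_2$.
It is birational to $D\times\PP^1$, and exactly two divisors lie above the last edge $\varepsilon$ of $\gamma$, namely $D\times\{0\}$ and $D\times\{\infty\}$.
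Both map birationally to $\varepsilon$.
The construction above, with the projection $E\rat D$, now gives a $\delta$-retraction from $Y_2$ to $D$.
This is again excluded.

Hence $Y_1$ is the only vertex over $w_1$, and it has only one edge in $G$.
As $Y_1$ has multiplicity one, $\ord_{Y_1}$ is unramified over $M'$, so its residue degree is $\delta$.
By (C2), $\ord_D$ is the only extension of its restriction to $\kappa(w_1)$, and its residue degree is one.
This is (b).

For (1), let $M_0(s)$ be a ruled extension of $M$ of degree $\delta$.
Take for $\cY$ a model prepared for this extension and obtained from $\cX$ by admissible blow-ups.
Take for $\gamma$ its subdivided chain, and define $\cX'$ and $G$ as before.
If $\cZ$ is an snc model of $M_0$, then $\Gamma(\cZ\times\PP^1)$ has no edges.
Choose admissible blow-ups $\cX''\to\cZ\times\PP^1$ such that $\cX''$ dominates $\cX'$.
By Lemma \ref{lem:tree}, $G$ has a vertex of valence one whose edge is a section.
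It lies over $Y_1$ or $Y_2$, and it yields a pure $\delta$-retraction as above.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

Fix $d$ and put $A=A(d)$.
Let $\Sigma$ be a surface of one of the following two types.
\begin{itemize}
\item Type I: $\Sigma\subset\PP^3$ is the cone over a smooth plane curve $C$ of degree $c$, where $A\le c\le2A$.
\item Type II: $\Sigma=\PP^2$.
\end{itemize}
In both cases $\tilde\Sigma$ is ruled.

Let $2A+6\le e\le d$.
By the definition of $A$, we can write
\[
e=a+p+1,\qquad A\le a\le2A,\qquad p\ge5\text{ prime}.
\]
Let $Z$ be the smooth curve cut out on $\Sigma$ by a generic form of degree $a$.
For $k\ge2$ put
\[
X=X(\Sigma,e,k),\qquad X'=X(\Sigma,p+1,k),\qquad D=X(Z,p+1,k).
\]
In type II we have $\gon(Z)=a-1$.
In type I we have
\begin{equation}\label{eq:gon}
\gon(Z)\ge(a-1)(c-1)+A-1>d
\end{equation}
and $g(C)=(c-1)(c-2)/2\le(a-1)(c-1)$.
Since $(A-1)(A-2)\ge2d$ and $A\ge8$, it follows that in both types
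\begin{equation}\label{eq:num}
g(Z)\ge d>p,\qquad\gon(Z)-3>h^{1,0}(\tilde\Sigma)=h^{1,0}(X').
\end{equation}

\subsection{The degeneration}

Consider the following divisors on $P_\Sigma$.
\begin{itemize}
\item $Y_1=\pi^{-1}(Z)=P_Z$ and $Y_2=X'$, so that $Y_1\cap Y_2=D$.
\item $Y_3=\tilde\Sigma\times\PP^{k-1}$, the hyperplane at infinity of the bundle.
\item $Y_4$, cut out by a further generic form of degree $e$.
\end{itemize}
Their sum has simple normal crossings.
Let $s_i$ be a section defining $Y_i$.
The form defining $Z$ pulls back to $s_1s_3^a$.
For $r\ge1$, let $\cX_r\subset P_\Sigma\times\Spec\C[[t]]$ be given by
\[
s_1s_2s_3^a=t^rs_4 .
\]
This equation comes from a form of degree $e$ whose coefficients are algebraically independent over the field of definition of $\Sigma$.
Hence a field isomorphism $\C\cong\overline{K}$ identifies $X$ with the geometric generic fiber of $\cX_1$.
Any subfield of finite index of $\C(X)$ containing $\C$, and any finite ruled extension of $\C(X)$, descends to the generic fiber of $\cX_r$ for some $r$.

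\begin{Lem}\label{lem:resol}
The scheme $\cX_r$ has a resolution $\cX$ satisfying Condition \ref{cd:chain}.
The ends of the chain are the strict transforms of $Y_1$ and $Y_2$, and the edge at each end is the strict transform of $D$.
\end{Lem}

\begin{proof}
The equation is binomial in local coordinates, so the normalization of $\cX_r$ is a toroidal embedding.
Take a projective toroidal resolution \cite{KKMS} which is an isomorphism over the regular locus.
Each of its strata is birational to the product of a torus and a stratum of the normalization.
A non-ruled edge must therefore lie over a stratum of codimension $2$, hence over the generic point of a component of some $Y_i\cap Y_j$.

Over $Y_1\cap Y_4$ and $Y_2\cap Y_4$ the family is smooth, so there is no edge.
Over $Y_3\cap Y_j$ the stratum is birational to a component of $Y_3\cap Y_j$, because $s_j$ occurs in the equation with exponent one.
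These varieties are ruled: $Y_3\cap Y_1=Z\times\PP^{k-1}$, while $Y_3\cap Y_2$ and $Y_3\cap Y_4$ are products of $\tilde\Sigma$ with a hypersurface in $\PP^{k-1}$.
Over $D$ the local equation is $xy=t^r$, and its resolution is the required chain.
\end{proof}

\subsection{The inductive step}

\begin{Lem}\label{lem:noretr}
There is no $\delta$-retraction from $X'$ to $D$, for any $\delta$.
\end{Lem}

\begin{proof}
Use the notation of Definition \ref{def:retr}.
All $1$-forms on $D$ come from $Z$, so $\theta$ induces an automorphism $\theta_Z$ of $Z$.
The map $X'\rat\Sym^mD\to\Pic^mZ$ gives a linear map $H^0(Z,K_Z)\to H^0(X',\Omega^1)$.
Its composite with restriction to $D'$ is
\[
\omega\mapsto\varphi^*\pi^*(m_1+m_2\theta_Z^*)\,\omega .
\]
By Lemma \ref{lem:rank}, this composite has rank at least $\gon(Z)-3$.
That contradicts \eqref{eq:num}.
\end{proof}

\begin{Lem}\label{lem:gain}
If $P_Z\rat Y'$ is dominant of degree $\delta_1$ and $X'$ dominates $Y'$, then $\delta_1\ge a-1$.
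\end{Lem}

\begin{proof}
We may assume that $\delta_1<\gon(Z)$.
Then the images in $Z$ of the fibers define a nonconstant map $Y'\rat\Sym^{\delta_1}Z\hookrightarrow\Pic^{\delta_1}Z$.
Its pull-back to $P_Z$ factors through $Z$.
Thus its image is a curve $Z'$, and $Z\to Z'$ has degree at most $\delta_1$, as in Proposition \ref{prop:prim}.

Its pull-back to $X'$ is also nonconstant, so $\Sigma$ is of type I.
All $1$-forms on $X'$ then come from $C$, so $C$ dominates $Z'$.
Hence
\[
\gon(Z)\le\delta_1\gon(Z')\le\delta_1\gon(C)=\delta_1(c-1),
\]
and \eqref{eq:gon} gives the claim.
\end{proof}

\begin{Prop}\label{prop:step}
We have $\ur(X)\ge p$ and
\[
\mu(X)\ge\min\{\,p,\ \mu(D),\ \ur(X')+1,\ \mu(X')+a-1\,\}.
\]
\end{Prop}

\begin{proof}
Let $\delta<p$.
By \eqref{eq:num}, Proposition \ref{prop:D}(1),(2) and Lemma \ref{lem:noretr}, the models of Lemma \ref{lem:resol} satisfy the hypotheses of Proposition \ref{prop:edge}.
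Part (1) of that proposition gives $\ur(X)\ge p$.

Now consider a subfield of index $\delta$, with $2\le\delta<\min\{p,\mu(D)\}$.
Case (b) of Proposition \ref{prop:edge}(2) is impossible by Proposition \ref{prop:D}(3).
So $\ord_{Y_1}$ and $\ord_{Y_2}$ have the same restriction $w$ to the subfield.
Put $\delta_i=[\C(Y_i):\kappa(w)]$.
The fundamental inequality for extensions of valuations gives
\[
\delta\ge\delta_1+\delta_2 .
\]
If $\delta_2=1$, then $\C(P_Z)$ is a ruled extension of $\C(X')$ of degree $\delta_1$, and so $\delta\ge\ur(X')+1$.
If $\delta_2\ge2$, then $\delta_2\ge\mu(X')$, while $\delta_1\ge a-1$ by Lemma \ref{lem:gain}.
\end{proof}

\subsection{The two inductions}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
For both types, all $k\ge2$ and all $1\le e\le d$, we have
\[
\ur(X(\Sigma,e,k))\ge e-2A-5 .
\]
This is trivial for $e\le2A+5$, and otherwise it follows from Proposition \ref{prop:step}.
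Hence $\ur(X')+1\ge e-4A-4$ in that proposition, and also $p\ge e-4A-4$.
We obtain
\begin{equation}\label{eq:rec}
\mu(X)\ge\min\{\,e-4A-4,\ \mu(D),\ \mu(X')+a-1\,\}.
\end{equation}

Let $\Sigma$ be of type I and $k\ge2$.
We claim that
\begin{equation}\label{eq:I}
\mu(X(\Sigma,e,k))\ge e-4A-4-e/A\qquad(1\le e\le d).
\end{equation}
This is trivial for $e\le2A+5$.
For larger $e$, Proposition \ref{prop:prim} and \eqref{eq:gon} give $\mu(D)\ge p$.
By induction on $e$, and because $a\ge A$,
\[
\mu(X')+a-1\ge e-4A-4-\frac{e-a}{A}-1\ge e-4A-4-\frac eA .
\]
So \eqref{eq:I} follows from \eqref{eq:rec}.

Now let $\Sigma=\PP^2$ and $k\ge3$.
Here $Z$ is a plane curve whose degree lies in $[A,2A]$, so the cone over $Z$ is of type I.
By \eqref{eq:shift} and \eqref{eq:I},
\[
\mu(D)\ge(e-a)-4A-4-e/A\ge e-6A-4-e/A .
\]
The same induction now gives
\[
\mu(X(\PP^2,e,k))\ge e-6A-4-e/A\qquad(1\le e\le d).
\]
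Take $e=d$ and $k=n-1$.
Since $4\le A/2$ and $d/A\le A/2$, the right-hand side is at least $d-7A$.
\end{proof}

\section{Unirational fields and fibrations}\label{sec:cor}

We close with two applications.
A purely transcendental extension of $\C$ has subfields of every finite index.
The first application shows that unirational fields can behave very differently.

\begin{Cor}
For each $N$ there is a finitely generated unirational extension of $\C$, of positive transcendence degree, which has no proper subfield of index at most $N$ containing $\C$.
One can take the function field of a very general hypersurface of degree $N+O(N^{0.525})$ and any sufficiently large dimension.
\end{Cor}

\begin{proof}
Smooth complex hypersurfaces of fixed degree and sufficiently large dimension are unirational \cite{HMP}.
Apply Theorem \ref{thm:main1}.
\end{proof}

The second application concerns fibrations over an arbitrary base.

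\begin{Cor}
Let $X$ be as in Theorem \ref{thm:main2}, and assume that $d-7A(d)\ge3$.
Let $X\rat B$ be a dominant rational map with generic fiber $X_\xi$ of dimension $r\ge1$.
Then every dominant rational map $X_\xi\rat\PP^r$ over $\C(B)$ has degree at least $d-7A(d)$.
In particular, $\irr(X)/d\to1$ as $d\to\infty$, uniformly in $n$.
\end{Cor}

\begin{proof}
Such a map gives a map $X\rat B\times\PP^r$ of the same degree.
It is not birational, because $\mu(B\times\PP^r)=2<\mu(X)$.
So its degree is at least $\mu(X)$.
For the last statement, take $B$ to be a point.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} S.~Abhyankar, On the valuations centered in a local domain, \emph{Amer. J. Math.} \textbf{78} (1956), 321--348.

\bibitem{BHP} R.~C.~Baker, G.~Harman and J.~Pintz, The difference between consecutive primes, II, \emph{Proc. London Math. Soc.} \textbf{83} (2001), 532--562.

\bibitem{BDELU} F.~Bastianelli, P.~De Poi, L.~Ein, R.~Lazarsfeld and B.~Ullery, Measures of irrationality for hypersurfaces of large degree, \emph{Compos. Math.} \textbf{153} (2017), 2368--2393.

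\bibitem{BBPZ} C.~B\"ohning, H.-C.~Graf von Bothmer, A.~Pirutka and Z.~Zhang, Stable irrationality of quartic hypersurfaces, arXiv:2611.15702.

\bibitem{CCZ} N.~Chen, B.~Church and J.~Zhao, Curves on complete intersections and measures of irrationality, preprint, 2024.

\bibitem{CJS} N.~Chen, L.~Ji and D.~Stapleton, Fano hypersurfaces with no finite order birational automorphisms, arXiv:2208.07396.

\bibitem{CS} N.~Chen and D.~Stapleton, Fano hypersurfaces with arbitrarily large degrees of irrationality, \emph{Forum Math. Sigma} \textbf{8} (2020), e24.

\bibitem{Ch} R.~Cheng, Geometry of $q$-bic hypersurfaces, arXiv:2205.05273.

\bibitem{EP} A.~J.~Engler and A.~Prestel, \emph{Valued fields}, Springer, 2005.

\bibitem{Fi} E.~Fiammengo, Hypersurfaces that are far from ruled, arXiv:2611.22972.

\bibitem{Fu} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{HMP} J.~Harris, B.~Mazur and R.~Pandharipande, Hypersurfaces of low degree, \emph{Duke Math. J.} \textbf{95} (1998), 125--160.

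\bibitem{HM} J.~Harris and D.~Mumford, On the Kodaira dimension of the moduli space of curves, \emph{Invent. Math.} \textbf{67} (1982), 23--88.

\bibitem{Ho} J.~Hotchkiss, The rationality problem for hypersurfaces of degree at least five, arXiv:2610.10509.

\bibitem{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem{Ko95} J.~Koll\'ar, Nonrational hypersurfaces, \emph{J. Amer. Math. Soc.} \textbf{8} (1995), 241--249.

\bibitem{Ko96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{La} R.~Lazarsfeld, Lectures on linear series, in \emph{Complex algebraic geometry}, IAS/Park City Math. Ser. 3, Amer. Math. Soc., 1997, 161--219.

\bibitem{LM} R.~Lazarsfeld and O.~Martin, Measures of association between algebraic varieties, II: self-correspondences, arXiv:2302.14198.

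\bibitem{LLZ} Y.~Lee, Y.~Luo and D.-Q.~Zhang, Morphisms from a very general hypersurface, arXiv:1908.06894.

\bibitem{LP} Y.~Lee and G.~P.~Pirola, On subfields of the function field of a general surface in $\PP^3$, arXiv:1409.1097.

\bibitem{NO} J.~Nicaise and J.~C.~Ottem, Tropical degenerations and stable rationality, \emph{Duke Math. J.} \textbf{171} (2022), 3023--3075.

\bibitem{Ohm} J.~Ohm, The ruled residue theorem for simple transcendental extensions of valued fields, \emph{Proc. Amer. Math. Soc.} \textbf{89} (1983), 16--18.

\bibitem{RG} M.~Raynaud and L.~Gruson, Crit\`eres de platitude et de projectivit\'e, \emph{Invent. Math.} \textbf{13} (1971), 1--89.

\bibitem{Sc} S.~Scully, Rational morphisms between quasilinear hypersurfaces, arXiv:1111.3869.

\bibitem{Sh} E.~Shinder, Variation of stable birational types of hypersurfaces (with an appendix by C.~Voisin), in \emph{Recent developments in algebraic geometry}, London Math. Soc. Lecture Note Ser. 478, Cambridge Univ. Press, 2022.

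\bibitem{To} B.~Totaro, Birational geometry of quadrics in characteristic 2, \emph{J. Algebraic Geom.} \textbf{17} (2008), 577--597.

\end{thebibliography}

\end{document}
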